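\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Knots with the same $0$--surgery]{Topological concordance of knots with the same $0$--surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the Akbulut--Kirby conjecture in the topological category. There are infinitely many knots which share a $0$--surgery and which, however they are oriented, are linearly independent in the topological concordance group. There are also knots with diffeomorphic $0$--traces which are not topologically concordant up to reversal, and the Mazur pattern moves the topological concordance class of every knot which is not algebraically slice. The proofs use a cup product invariant of coloured knots to show that the longitude survives in a Heisenberg colouring of any concordance exterior.
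\end{abstract}

\maketitle

\section{Introduction}

The \emph{$0$--trace} $X_K$ of a knot $K\subset S^3$ is obtained by attaching a $0$--framed $2$--handle to the $4$--ball along $K$. Its boundary $M_K$ is the \emph{$0$--surgery} of $K$. Two oriented knots are \emph{topologically concordant} if they cobound a locally flat annulus in $S^3\times[0,1]$. A \emph{colouring} of a manifold is a homomorphism from its fundamental group to a countable group, and a colouring of $K$ is a colouring of its exterior $E_K$. The colourings of $M_K$ are those colourings of $K$ which kill the longitude. All metabelian colourings are among them.

Akbulut and Kirby conjectured that knots with the same $0$--surgery are concordant \cite[Problem 1.19]{Kir}. A knot need not be concordant to its reverse \cite{Liv}, so the conjecture is read up to reversal. In the smooth category it was disproved by Yasui \cite{Yas}, following work of Cochran, Franklin, Hedden and Horn on homology cobordant $0$--surgeries \cite{CFHH}. Miller and Piccirillo found smooth counterexamples with diffeomorphic $0$--traces, and they recorded the topological statement as a conjecture \cite[Conjecture 1.15]{MP}. Kegel and Motegi \cite{KM} recently gave knots with diffeomorphic $n$--traces which are not topologically concordant, for each framing $n\neq0$. In this paper we settle the case of framing $0$. Our main theorems are:

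\begin{thm}\label{T:surg}
There is an infinite family of knots whose $0$--surgeries are all orientation-preservingly homeomorphic and which, for any choice of orientations, are linearly independent in the topological concordance group.
\end{thm}

\begin{thm}\label{T:trace}
Let $K$ be a knot which is not algebraically slice, and let $n\geq1$. There are knots $K_0,\ldots,K_n$ with orientation-preservingly diffeomorphic $0$--traces such that $K_0$ is topologically concordant to $K$, and no two of the $K_i$ are topologically concordant for any choice of orientations.
\end{thm}

The approach has a parallel in Moskovich's work on dihedral colourings \cite{Mos}. He modifies a coloured knot only by surgery in the kernel of its colouring, and he shows that such surgery preserves a cup product formed from the colouring class, his \emph{coloured untying invariant}. We use the corresponding cup product for metabelian colourings. Our knots are built by modifications along curves in the kernel of every metabelian colouring, which leave this invariant alone. For the colouring supplied by a hypothetical concordance the invariant turns out to be non-zero. Because a concordance exterior has no second homology, the colouring lifts to a group of Heisenberg type, and the invariant becomes the colour of the longitude. The lifted colouring therefore does not extend over the $0$--surgery, and its von Neumann $\rho$--invariant is able to tell our knots apart.

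Section \ref{S:moves} collects the moves which we use and their effect on $\rho$--invariants. The knots of Theorem \ref{T:surg} are constructed in Section \ref{S:surg}, by a variant of Osoinach's annulus twist \cite{Oso}. Those of Theorem \ref{T:trace} are constructed in Section \ref{S:trace} from dualizable patterns \cite{Bra,GM,MP}. The cup product invariant is defined in Section \ref{S:inv}, and in Section \ref{S:noteq} it is used to complete both proofs.

Some hypothesis on $K$ is needed in Theorem \ref{T:trace}, since a knot which shares its $0$--surgery with a topologically slice knot is topologically slice \cite{KMe,FQ}. Our method leaves the following open.

\begin{quest}
Does Theorem \ref{T:trace} hold for every knot which is not topologically slice?
\end{quest}

Section \ref{S:appl} contains two applications to satellite operators of winding number one. The Mazur pattern acts non-trivially on smooth concordance \cite{CFHH}. Manchester \cite{Man} gave evidence that it acts as the identity on topological concordance, showing in particular that Casson--Gordon invariants and metabelian $\rho$--invariants do not detect its action. We prove that it moves every knot which is not algebraically slice, and that it does not act by a homomorphism.

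\section{Basic moves}\label{S:moves}

\begin{notation}
Manifolds are compact and oriented. Concordances, and $4$--manifolds other than traces, are topological. We write $O$ for the unknot, $T$ for the right-hand trefoil, and $-K$ for the reversed mirror image of $K$. The meridian and longitude are $\mu$ and $\ell$, and $\T$ is a torus with basis $\mu,\ell$. For a group $G$ we set $G'=[G,G]$ and $\gamma_3G=[G,G']$. A tilde denotes the infinite cyclic cover given by $\mu\mapsto1$, $\ell\mapsto0$, and $t$ generates its deck group.
\end{notation}

A colouring $\phi\colon\pi_1M\to\Gamma$ of a closed $3$--manifold has a von Neumann invariant $\rho(M,\phi)\in\mathbb{R}$. We use the following properties, for which general references are \cite[Section 5]{COT} and \cite{CO}.

\begin{enumerate}
\item[(R1)] If $\phi$ extends over a $4$--manifold $V$ with $\partial V=M$, then $\rho(M,\phi)$ is the $L^2$--signature of $V$ over $\Gamma$ minus its ordinary signature.
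\item[(R2)] $\rho(M,\phi)$ depends only on $M$ and $\ker\phi$, and it changes sign with the orientation. Hence it vanishes if an orientation-reversing homeomorphism of $M$ preserves $\ker\phi$.
\item[(R3)] For fixed $M$ the numbers $\rho(M,\phi)$ are bounded (Cheeger--Gromov \cite{ChG}).
\item[(R4)] If a colouring of $M_J$ has cyclic image of finite order $d$, its $\rho$--invariant is the average of the Levine--Tristram signatures of $J$ over the $d$th roots of unity.
\item[(R5)] Call $\Gamma$ \emph{admissible} if, for some prime $p$, it has a finite normal series with abelian quotients whose torsion is $p$--primary. A finite CW pair with trivial integral homology has vanishing $L^2$--Betti numbers over any admissible group (Cha--Orr \cite[Section 6]{CO}).
\end{enumerate}

A \emph{homology circle} is a $4$--manifold $W$ with the integral homology of $S^1$, with connected boundary, such that $H_1(\partial W)\to H_1(W)$ is an isomorphism. Exteriors of slice discs and of concordances are examples. By (R1), and by (R5) for the pair $(W,S^1)$,
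\begin{equation}\label{E:vanish}
\rho(\partial W,\phi)=0\quad\text{for every colouring $\phi$ of $W$ by an admissible group.}
\end{equation}

Our first move is \emph{infection} of a $3$--manifold along a framed knot $\alpha$ by a knot $J$. It replaces a tubular neighbourhood of $\alpha$ by $E_J$, matching the meridian of $J$ with the framing curve of $\alpha$ and the longitude of $J$ with the meridian of $\alpha$. If $\alpha\subset E_K$ is a $0$--framed unknot in $S^3$, infection turns $K$ into a knot $K(\alpha;J)$ in $S^3$. If moreover $\alpha$ has linking number zero with $K$, then $M_{K(\alpha;J)}$ is obtained by infecting $M_K$ along the null-homologous knot $\alpha$ with its Seifert framing.

Our second move is \emph{insertion of a cylinder} along a copy of $\T$. A \emph{cylinder} is a connected $3$--manifold $Z$ with two boundary components, its \emph{ends}, identified with $-\T$ and $\T$ so that the two inclusions induce the same isomorphism on $H_1$. Cylinders can be stacked. We write $Z^{-1}$ for $Z$ with its orientation reversed and its ends exchanged, and $\wh Z$ for the result of gluing the ends together. The exterior of a pattern $P$ of winding number one in a solid torus is a cylinder $Z_P$, and $E_{P(K)}=E_K\cup Z_P$. This view of satellite operators is due to Davis and Ray \cite{DR}.

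We call $Z$ \emph{Alexander trivial} if $H_1(\wt Z;\Q)$ has dimension one, in which case it is spanned by a lift of $\ell$ from either end. Equivalently, filling an end along $\ell$ gives a manifold with trivial rational Alexander module. The property is preserved by inversion and, by Mayer--Vietoris, by stacking. For $Z_P$ it says that $P(O)$ has Alexander polynomial one.

The two moves have a common description. Let $S$ be a circle or a torus, and let $Y$ be $M_J$ or $\wh Z$ respectively. Then $Y$ contains $S$, as the core of the surgery or as the glued ends, and there is a retraction $r\colon Y\to S$ because $S$ is aspherical and carries the first homology of the piece $Y-\nu S$. The move turns $M_0$ into
\[
M=(M_0-\nu S)\cup(Y-\nu S).
\]
Using $r$ to collapse the new piece onto $\nu S$ gives a degree one map $f\colon M\to M_0$.

The next lemma is standard in the case of infection \cite[Lemma 2.3]{CHL}.

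\begin{lem}\label{L:sat}
Let $M_0$ be closed, and let $\phi$ be a colouring of $M$ which has abelian image on the new piece. Then $\phi=\phi_0f_*$ for a colouring $\phi_0$ of $M_0$, and
\[
\rho(M,\phi)=\rho(M_0,\phi_0)+\rho(Y,\phi_0r_*).
\]
\end{lem}

\begin{proof}
By van Kampen's theorem $f_*$ is onto, and its kernel is normally generated by the commutator subgroup of the new piece. This gives $\phi_0$. Glue $M_0\times[0,1]$ to $Y\times[0,1]$ along $\nu S\times\{1\}$ to get a cobordism $V$ from $M_0\sqcup Y$ to $M$. It retracts to $M_0$ by means of $r$, so $\phi_0$ extends over it. The map $H_1(S)\to H_1(Y)$ is split injective, both with rational coefficients and with coefficients in the von Neumann algebra. By Mayer--Vietoris, all of $H_2(V)$ comes from the boundary in both cases. Both signatures vanish, and (R1) applies.
\end{proof}

For a cylinder $Z$ set $\rho(Z)=\rho(\wh Z,r_*)$, and for a pattern set $\rho(P)=\rho(Z_P)$.

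\begin{lem}\label{L:add}
The number $\rho(Z)$ is independent of $r$. It is additive under stacking, and $\rho(Z^{-1})=-\rho(Z)$.
\end{lem}

\begin{proof}
When the retractions are stacked along with the cylinders, additivity is Lemma \ref{L:sat} with $M_0=\wh Z_1$ and $Y=\wh Z_2$. Two choices of $r$ differ by an element of $H^1(Z,\partial Z;\Z^2)\cong\Z^2$, which can be realized in a collar of one end. A collar closes up to a $3$--torus, and this contributes zero by (R2) applied to $-\mathrm{id}$. The last statement also follows from (R2).
\end{proof}

We obtain cylinders by surgery in the kernel of the identity colouring of $\T\times[0,1]$. Let $U\subset\T\times(0,1)$ be a null-homotopic knot with framing $\epsilon=\pm1$. Let $x$ and $y$ be the deck transformations of $\mathbb{R}^2\times[0,1]$ which correspond to $\mu$ and $\ell$. Choose a lift $U_0$ of $U$, with framing curve $U_0'$, and put
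\[
\lambda(x,y)=\sum_{i,j}\mathrm{lk}(U_0',x^iy^jU_0)\,x^iy^j.
\]
Then $\lambda(x^{-1},y^{-1})=\lambda(x,y)$ and $\lambda(1,1)=\epsilon$. Surgery on $U$ gives a cylinder $Z$ whose universal abelian cover has first homology $\Z[x^{\pm1},y^{\pm1}]/(\lambda)$. Filling an end along $\ell$ gives a manifold with Alexander polynomial $\lambda(t,1)$, so $Z$ is Alexander trivial if $\lambda(t,1)=\epsilon$.

\begin{lem}\label{L:area}
For this cylinder, $\rho(Z)$ is $-2\epsilon$ times the normalized area of the subset of $S^1\times S^1$ on which $\epsilon\lambda<0$.
\end{lem}

\begin{proof}
The trace of the surgery is a cobordism over $\Z^2$ from the $3$--torus to $\wh Z$, and it has signature $\epsilon$. With coefficients in a non-trivial unitary character $(x,y)$ of $\Z^2$ the $3$--torus is acyclic, so the intersection form is the $1\times1$ matrix $\lambda(x,y)$. The $L^2$--signature over $\Z^2$ is the integral of the signs of these numbers. Now apply (R1).
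\end{proof}

\section{Knots with the same $0$--surgery}\label{S:surg}

In this section we prove the first part of Theorem \ref{T:surg}, by constructing the knots and identifying their $0$--surgeries. Their independence is proved in Section \ref{S:noteq}.

The fibre surface $F\subset E_T$ of the trefoil is a plumbing of two Hopf bands, whose cores $a$ and $b$ meet once. They freely generate $\pi_1F=(\pi_1E_T)'$, and $\ell$ is conjugate to $[a,b]^{\pm1}$.

\begin{prop}\label{P:alpha}
There are a knot $\alpha\subset E_T$ and an orientation-preserving homeomorphism $h$ of $M_T$ such that, for every $n$, the knot $\alpha_n=h^n(\alpha)$ lies in $E_T$, is unknotted in $S^3$, and is freely homotopic in $E_T$ to $[a^n,b]^{\pm1}$.
\end{prop}

\begin{proof}
Cap $F$ off to a torus $\wh F\subset M_T$, with a neighbourhood $\wh F\times[-1,2]$ which meets $E_T$ in $F\times[-1,2]$. Let $A\subset\operatorname{int}F$ be an annular neighbourhood of $a$. Identify $\wh F$ with $S^1\times S^1$ so that $A$ is the product of the first circle with an arc. Define
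\[
h(u,v,s)=(e^{2\pi is}u,v,s)\quad\text{on }\wh F\times[0,1],
\]
and let $h$ be the identity elsewhere. It preserves
\[
Y_0=\bigl(E_T-F\times(0,1)\bigr)\cup\bigl(A\times[0,1]\bigr).
\]
Let $A^+\subset\operatorname{int}F$ be a slightly wider annulus, and let $Y_1\supset Y_0$ be the exterior in $S^3$ of the two solid tori $(A^+-\operatorname{int}A)\times[0,1]$. Their cores form a Hopf link $L$, so $\pi_1Y_1=\Z^2$. The restriction of $h$ to $Y_0$ extends by the identity to a homeomorphism $\tau$ of $Y_1$.

Consider two arcs of $b$. The arc $\beta$ is the complement of a small interval around $a\cap b$, so that its endpoints are in the interior of $A$. The arc $\delta$ crosses $A^+$ and has its endpoints just outside it. Put
\[
\alpha^\beta=\partial(\beta\times[-1,2])\subset Y_0,\qquad
\alpha^\delta=\partial(\delta\times[-1,2])\subset Y_1.
\]
The map $h^n$ winds each vertical side of $\alpha^\beta$ around $a$ a total of $n$ times. Projecting to $F$ shows that $h^n(\alpha^\beta)$ is freely homotopic in $E_T$ to $[a^n,b]^{\pm1}$. The curve $\alpha^\delta$ is an unknot which misses $A\times[0,1]$, so it is fixed by $\tau$.

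Each of the two rectangles meets each component of $L$ once, and the signs agree when $\beta$ and $\delta$ are oriented along $b$. So $\alpha^\beta$ and $\alpha^\delta$ are homologous in $Y_1$, and therefore homotopic there. Consequently a sequence of self-crossing changes turns $\alpha^\beta$ into a knot which is isotopic to $\alpha^\delta$ in $Y_1$. Each crossing change can be made by a finger move along an arc which joins the knot to itself in the complement of $L$. The complement of $Y_0$ in $S^3$ is a thickened pair of pants, and it is a regular neighbourhood of a graph consisting of $L$ and one further edge. By general position each guiding arc misses this graph, and so it can be pushed into $Y_0$.

Making the moves one at a time, we obtain a knot $\alpha\subset Y_0$ which is homotopic to $\alpha^\beta$ in $Y_0$ and isotopic to $\alpha^\delta$ in $Y_1$. Then $\alpha_n=h^n(\alpha)$ is homotopic in $Y_0\subset E_T$ to $h^n(\alpha^\beta)$. Also $\alpha_n=\tau^n(\alpha)$ is isotopic in $Y_1\subset S^3$ to the unknot $\tau^n(\alpha^\delta)=\alpha^\delta$.
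\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surg} (first part)]
Put $T_n=T(\alpha_n;T)$. The homeomorphism $h^n$ carries $\alpha$ to $\alpha_n$ and preserves Seifert framings. It therefore induces an orientation-preserving homeomorphism $M_{T_0}\cong M_{T_n}$. Our family consists of the knots $T_q$ with $q$ prime.
\end{proof}

\section{Knots with the same $0$--trace}\label{S:trace}

Here we construct the patterns which are used for Theorem \ref{T:trace}. A cylinder is \emph{dualizable} if filling either one of its ends along $\mu$ gives a solid torus. The following lemma is a form of the construction in \cite{Bra,GM,MP}, and we recall its proof.

\begin{lem}\label{L:dual}
A dualizable, Alexander trivial cylinder $Z$ is the exterior of a pattern $P$. There is a knot $J$ with Alexander polynomial one such that, for every $K$, the traces $X_{P(K)}$ and $X_{K\#J}$ are orientation-preservingly diffeomorphic.
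\end{lem}

\begin{proof}
Filling both ends along $\mu$ gives $S^1\times S^2=\partial(S^1\times B^3)$. Let $c_0$ and $c_1$ be the cores of the fillings, framed by $\ell$. The pattern $P$ is $c_1$ in the solid torus $S^1\times S^2-\nu c_0$. Tie $K$ into a small arc of $c_0$, and attach $2$--handles to $S^1\times B^3$ along $c_0\#K$ and $c_1$. Each of these knots meets some $2$--sphere transversely in one point, so either handle cancels the $1$--handle and exhibits the result as a knot trace.

If we cancel with $c_1$, then $c_0$ becomes a knot $J$ whose exterior is $Z$ with one end filled along $\ell$. Hence $J$ has Alexander polynomial one, and the remaining handle is attached along $K\#J$.

Suppose instead that we cancel with $c_0\#K$. The exterior of this knot in $\nu c_0$ is the union of $E_K$ with the product of a pair of pants and the circle $\mu$. Integral surgery makes this product into a collar, so it turns $\nu c_0$ into $E_K$, with $(\mu,\ell)$ as meridian and longitude up to a common sign. Thus $c_1$ becomes the satellite with pattern $P$ of $K$ or of its reverse. The sign does not depend on $K$, and it is corrected by reversing $K$ and $J$, since a trace does not depend on the orientation of its knot.

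In both cases the remaining framing curve is null-homologous in the knot exterior, so the framing is $0$.
\end{proof}

\begin{prop}\label{P:patterns}
There are patterns $P_0,P_1,P_2,\ldots$ of winding number one, with $P_0$ the core of the solid torus, whose exteriors are dualizable and Alexander trivial, and for which the numbers $\rho(P_k)$ are distinct.
\end{prop}

\begin{proof}
In $\T\times[0,1]$ take oppositely oriented copies of $\mu$ at heights $\frac14$ and $\frac34$. Join them by a thin band whose interior lies between these heights, and give the resulting null-homotopic knot $U$ the framing $+1$.

Fill the lower end along $\mu$. The lower circle now bounds a disc below height $\frac14$, which can be retracted along the band. So $U$ is isotopic to the upper circle, it bounds a disc in the solid torus, and surgery on it returns a solid torus. The same holds at the other end. Thus surgery on $U$ gives a dualizable cylinder, whatever the band may be.

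For a flat vertical band $U$ bounds a rectangle, the surgery is trivial, and $\lambda=1$. We now clasp the band with itself, as in Levine's realization of knot polynomials \cite{Lev65}. The two edges of a lift of the band are oppositely oriented, and they lie on lifts of $U$ which differ by $x$. So pushing a finger of the band around a loop $g\in\pi_1\T$ and through the band makes four crossing changes, whose total effect is to add
\[
\pm(1-x)(1-x^{-1})(g+g^{-1})
\]
to $\lambda$. Either sign can be realized. Make $k$ such moves with $g=y$, and $k$ of the opposite sign with $g=1$, so as to obtain
\[
\lambda_k=1-k(2-x-x^{-1})(2-y-y^{-1}).
\]
Let $P_k$ be the corresponding pattern. Since $\lambda_k(t,1)=1$, its exterior is Alexander trivial. The area of the set $\{k|1-x|^2|1-y|^2>1\}$ increases strictly with the integer $k\geq0$, so the $\rho(P_k)$ are distinct by Lemma \ref{L:area}.
\end{proof}

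\section{An invariant for metabelian colourings}\label{S:inv}

Let $B$ be a $\Q[t^{\pm1}]$--module, and let $\psi\colon\pi_1E_K\to B\rtimes\Z$ be a colouring which lifts the abelianization. It induces a module map $\psi_*$ from $\A_K=H_1(\wt E_K;\Q)=H_1(\wt M_K;\Q)$ to $B$. Choose a Seifert surface with standard generators $a_i,b_i$, so that $\ell=\prod[a_i,b_i]$, and define
\[
\omega(K,\psi)=\sum_i\psi(a_i)\wedge\psi(b_i)\in\textstyle\bigwedge^2_\Q B.
\]
This is our counterpart of the coloured untying invariant of \cite{Mos}. Like that invariant it is unchanged by $\pm1$--framed surgery in $\ker\psi$, since the Seifert surface can be chosen to miss the surgery curve.

\begin{lem}\label{L:omega}
The element $\omega(K,\psi)$ is independent of the choices and is fixed by $t$. If it vanishes, then $\dim\ker\psi_*\geq\frac12\dim\A_K$.
\end{lem}

\begin{proof}
A lift $\wh F$ of the capped-off Seifert surface represents the fundamental class in $H_2(\wt M_K;\Q)\cong\Q$, on which $t$ acts trivially. For $u,v\in\operatorname{Hom}_\Q(B,\Q)$ we have
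\[
\langle u\wedge v,\omega(K,\psi)\rangle=\langle\psi^*u\smile\psi^*v,[\wh F]\rangle.
\]
This proves the first statement. By Milnor's duality theorem \cite{Mil} the cup product on $H^1(\wt M_K;\Q)$ is non-singular. If $\omega(K,\psi)=0$ then the image of $\psi^*$ is isotropic, so $\psi_*$ has rank at most $\frac12\dim\A_K$.
\end{proof}

Now let $W$ be a homology circle, and put $H=(\pi_1W)'=\pi_1\wt W$. Let $N$ be the rationalization of the nilpotent group $H/\gamma_3H$ (see \cite{HMR}). It is a central extension
\[
1\to C\to N\to B\to1,\qquad B=H_1(\wt W;\Q),\quad C=(H'/\gamma_3H)\otimes\Q.
\]
Conjugation by a meridian gives an automorphism $t$ of $N$. We call the resulting map
\[
\phi\colon\pi_1W\to\Gamma=N\rtimes\Z
\]
the \emph{Heisenberg colouring} of $W$. The group $\Gamma$ is admissible and $\Gamma''\subset C$. The commutator in $N$ defines a $t$--equivariant linear map $\kappa\colon\bigwedge^2B\to C$. If a colouring $\psi$ of a knot $K$ by $B\rtimes\Z$ lifts to $\Gamma$, then the lift sends
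\begin{equation}\label{E:long}
\ell\longmapsto\kappa\bigl(\omega(K,\psi)\bigr).
\end{equation}
Reading a homology class from the colour of the longitude is a familiar idea for knot groups; see Johnson--Livingston \cite{JL} and Eisermann \cite{Eis}. What we need is that nothing is lost in passing to $W$.

\begin{lem}\label{L:inj}
The map $\kappa$ is injective on the vectors of $\bigwedge^2B$ which are fixed by $t$.
\end{lem}

\begin{proof}
Since $H_2(W)=H_3(W)=0$, the Milnor exact sequence \cite{Mil} shows that $t-1$ is invertible on $H_2(\wt W;\Q)$. This module is finitely generated over $\Q[t^{\pm1}]$, so it has finite dimension, and $t-1$ is invertible on each of its quotients. By the Stallings exact sequence \cite{Sta}
\[
H_2(\wt W;\Q)\to\textstyle\bigwedge^2B\xrightarrow{\ \kappa\ }C\to0,
\]
the kernel of $\kappa$ is such a quotient. So it contains no non-zero fixed vector.
\end{proof}

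\begin{prop}\label{P:survive}
Let $W$ be a homology circle with Heisenberg colouring $\phi$. Suppose that $\partial W$ contains the exterior of a knot $K$ whose meridian generates $H_1(W)$, and that $K$ is not algebraically slice. Then:
\begin{enumerate}
\item $\phi$ is injective on $\pi_1\partial E_K$.
\item If $Z\subset\partial W$ is an Alexander trivial cylinder attached to $\partial E_K$, then $\phi(\pi_1Z)$ is abelian.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi$ be the induced colouring of $K$ by $B\rtimes\Z$, so that $\psi_*\colon\A_K\to H_1(\wt W;\Q)$ is induced by inclusion. The Blanchfield form of $\partial W$ vanishes on the kernel of $H_1(\partial\wt W;\Q)\to H_1(\wt W;\Q)$ \cite[Theorem 4.4]{COT}, and it pulls back to the Blanchfield form of $K$. Hence $\ker\psi_*$ is an isotropic submodule of $\A_K$. If it had half the dimension of $\A_K$, then $K$ would be algebraically slice \cite{Kea,Lev69}. So its dimension is smaller, and $\omega(K,\psi)\neq0$ by Lemma \ref{L:omega}. By \eqref{E:long} and Lemma \ref{L:inj}, $\phi(\ell)$ is a non-zero vector of $C$ which is fixed by $t$. Since $\phi(\mu)$ projects to a generator of $\Z$, this proves (1).

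For (2), let $G\subset N$ be the image of $\pi_1\wt Z$. It is a torsion-free group of nilpotency class at most two, and $H_1(G;\Q)$ is spanned by $\phi(\ell)$. Then $G'\otimes\Q$ is a quotient of $\bigwedge^2H_1(G;\Q)=0$, so $G$ is abelian of rank one. Roots in $N$ are unique, so $G$ lies in the line $\Q\,\phi(\ell)\subset C$, which is central in $\Gamma$. The group $\phi(\pi_1Z)$ is generated by $G$ and $\phi(\mu)$, and is therefore abelian.
\end{proof}

\section{Separating the concordance classes}\label{S:noteq}

\subsection{Patterns}

The next proof plays a large signature against the Cheeger--Gromov bound, a device which is due to Cochran and Teichner \cite{CT}.

\begin{prop}\label{P:free}
Let $P$ and $Q$ be patterns of winding number one such that $P(O)$ and $Q(O)$ have Alexander polynomial one. If $K$ is not algebraically slice and $P(K)$ is topologically concordant to $Q(K)$, then $\rho(P)=\rho(Q)$.
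\end{prop}

\begin{proof}
Write $\sim$ for homology cobordism relative to the boundary. This relation is preserved by attaching a cylinder, and $Z_Q\times[0,1]$ shows that $Z_Q\cup Z_Q^{-1}\sim\T\times[0,1]$. The exterior of the concordance gives $E_K\cup Z_P\sim E_K\cup Z_Q$. Setting $Z=Z_P\cup Z_Q^{-1}$ we get $E_K\cup Z\sim E_K$, and by induction $E_K\cup Z^m\sim E_K$ for every $m\geq1$.

The last cobordism is a homology circle $W$. Its boundary is obtained from the fixed manifold $M_0=E_K\cup-E_K$ by inserting the Alexander trivial cylinder $Z^m$. By Proposition \ref{P:survive}, the Heisenberg colouring $\phi$ of $W$ is abelian on $Z^m$ and injective on $\pi_1\T$. Equation \eqref{E:vanish}, Lemmas \ref{L:sat} and \ref{L:add}, and (R2) now give
\[
0=\rho(\partial W,\phi)=\rho(M_0,\phi_0)+m\bigl(\rho(P)-\rho(Q)\bigr).
\]
By (R3) the term $\rho(M_0,\phi_0)$ is bounded independently of $m$. Thus $\rho(P)=\rho(Q)$.
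\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trace}]
By Propositions \ref{P:patterns} and \ref{P:free}, the knots $P_k(K)$ lie in distinct concordance classes. Each is then concordant to the reverse of at most one other. So we can choose $0=k_0<k_1<\cdots<k_n$ such that the classes of the $P_{k_i}(K)$ are distinct up to reversal. For $i\geq1$ let $J_i$ be the knot which Lemma \ref{L:dual} associates to $P_{k_i}$, and let $J_i^c$ be the connect-sum of the other $J_j$. Put
\[
K_0=K\#J_1\#\cdots\#J_n,\qquad K_i=P_{k_i}(K\#J_i^c).
\]
By Lemma \ref{L:dual}, $X_{K_i}\cong X_{K_0}$ for every $i$. Knots of Alexander polynomial one are topologically slice \cite{FQ}, so $K_i$ is concordant to $P_{k_i}(K)$ for $0\leq i\leq n$.
\end{proof}

\subsection{Connect-sums of trefoils}

For linear independence a bound on the term $\rho(M_0,\phi_0)$ is not enough, and we show that it vanishes. Let $M_0$ be the $0$--surgery of a connect-sum of $m_+$ copies of $T$ and $m_-$ copies of $-T$. It is the union of their exteriors $E_j^\pm$ with $\Sigma\times S^1$, where $\Sigma$ is a planar surface, the circle is the meridian, and the boundary curves of $\Sigma$ are the longitudes $\ell_j^\pm$.

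\begin{lem}\label{L:base}
Suppose that $m_+=m_-=m$, and let $p$ be a prime. Let $\phi_0$ be a colouring of $M_0$ by an admissible group $\Gamma_p$, through which the abelianization $\pi_1M_0\to\Z$ factors. Suppose that for each of the groups $\pi=\pi_1E_j^\pm$ the kernel of $\phi_0$ on $\pi$ is generated by $\gamma_3(\pi')$ and $(\ell_j^\pm)^p$. Then $\rho(M_0,\phi_0)=0$.
\end{lem}

\begin{proof}
To $M_0\times[0,1]$ attach $m$ copies of $E_T\times[-1,1]$, gluing the two ends of the $j$th copy to $E_j^\pm\times\{1\}$ so that oriented meridians match. This gives a cobordism $V$ from $M_0$ to $\Sigma_m\times S^1$, where $\Sigma_m$ is closed of genus $m$. By the hypothesis on kernels, the gluings induce isomorphisms $\phi_0(\pi_1E_j^+)\to\phi_0(\pi_1E_j^-)$. So $\phi_0$ extends to a colouring of $V$ by the corresponding multiple HNN extension $\Gamma^*\supset\Gamma_p$.

For any coefficients, $H_2(V,M_0)$ is the sum of the groups $H_1(E_j^+)$. Over the von Neumann algebra these have dimension zero, by (R5) for the pair $(E_T,\mu)$ and because $\phi_0(\mu)$ has infinite order. Over $\Q$ they are generated by the images of tori in $\Sigma_m\times S^1$, so all of $H_2(V;\Q)$ comes from the boundary. Thus both signatures of $V$ vanish, and $\rho(M_0,\phi_0)$ equals the $\rho$--invariant of $\Sigma_m\times S^1$ over $\Gamma^*$.

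Represent the stable letters by loops in $\Sigma_m\times\{\mathrm{pt}\}$, and extend $\Gamma_p\to\Z$ to $\Gamma^*$ by sending them to $0$. The composite $\pi_1\Sigma_m\times\Z\to\Gamma^*\to\Z$ is the second projection. The kernel of the colouring therefore lies in $\pi_1\Sigma_m$, and it is preserved by reflection of $S^1$. The lemma follows from (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surg} (second part)]
Suppose that a non-trivial combination $\sum n_qT_q$, over primes $q$, is slice. Let $W$ be the exterior of a slice disc, let $M=\partial W$, and let $\phi$ be the Heisenberg colouring. The manifold $M$ is obtained from a manifold $M_0$ as above by one infection in each $E_j^\pm$. In a summand which comes from $\pm T_q$ the infecting knot is $\pm T$, and the infection curve is congruent to the $q$th power of the longitude or its inverse modulo $\gamma_3(\pi_1F)$. This is all that we use about $T_q$. Because the trefoil is invertible, it holds for either orientation of $T_q$.

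\smallskip
\emph{Step 1: the colouring descends to $M_0$.} Let $\Pi$ be the normal closure in $\pi=\pi_1M$ of the groups of the infecting knots. The surjection $f_*\colon\pi\to\pi_1M_0$ has kernel in $\Pi'$, and it maps $\Pi$ into $(\pi_1M_0)''$. Hence $\Pi\subset\pi''\Pi'$. The image of $\Pi$ in the solvable group $\pi/\pi''$ is then perfect, so $\Pi\subset\pi''$. It follows that $\phi(\Pi)\subset C$ is abelian, and $\phi=\phi_0f_*$ as in Lemma \ref{L:sat}.

\smallskip
\emph{Step 2: the colours of the longitudes.} The infection curves are null-homologous, so $f$ induces an isomorphism on the homology of infinite cyclic covers. As $M_0$ is fibred, we may identify $\A=H_1(\wt M;\Q)$ with the homology of the fibre, which carries the intersection form $\Omega$. There is an orthogonal splitting $\A=\A_+\oplus\A_-$ according to the signs of the summands, and $\dim\A_\pm=2m_\pm$. The monodromy of the trefoil has no real eigenvector, so the quadratic form $\Omega(v,tv)$ is definite on each of $\A_+$ and $\A_-$.

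By Milnor duality \cite{Mil}, $(\wt W,\wt M)$ satisfies rational Poincar\'e duality of dimension three. The kernel $R$ of $\A\to B$ is therefore a $t$--invariant Lagrangian for $\Omega$, of dimension $m_++m_-$. The form $\Omega(v,tv)$ vanishes on $R$, so $R\cap\A_\pm=0$. This forces $m_+=m_-$, that is,
\begin{equation}\label{E:sum}
\textstyle\sum_qn_q=0.
\end{equation}
It also shows that $\A_+$ and $\A_-$ map isomorphically onto the same subspace $B_0\subset B$. Let $\theta\colon\bigwedge^2B_0\to\Q$ be the form $\Omega$ transported from $\A_+$. Because $R$ is isotropic, the form transported from $\A_-$ is $-\theta$. The curves $a$ and $b$ of each trefoil meet once, so the invariants $\omega_j^\pm\in\bigwedge^2B_0$ of the coloured trefoils $E_j^\pm$ satisfy $|\theta(\omega_j^\pm)|=1$.

By \eqref{E:long}, $\phi_0(\ell_j^\pm)=\kappa(\omega_j^\pm)$. Let $C_0\subset C$ be the span of these vectors. By Lemmas \ref{L:omega} and \ref{L:inj}, $C_0$ is fixed pointwise by $t$, and $\kappa$ identifies it with the span of the $\omega_j^\pm$. We may thus regard $\theta$ as a linear functional on $C_0$ which takes the value $1$ or $-1$ on the colour of every longitude.

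\smallskip
\emph{Step 3: reduction modulo a prime.} Fix a prime $p$, write $\Z_{(p)}$ for the localization of $\Z$ at $p$, and let
\[
D=\theta^{-1}(p\Z_{(p)})\subset C_0,\qquad\Gamma_p=\Gamma/D.
\]
The subgroup $D$ is central in $\Gamma$. The torsion subgroup of $C/D$ is $C_0/D\cong\Q/p\Z_{(p)}$, which is $p$--primary, so $\Gamma_p$ is admissible. From now on regard $\phi$ and $\phi_0$ as colourings by $\Gamma_p$. The colour of each $\ell_j^\pm$ has order exactly $p$.

On the group of each $E_j^\pm$, the kernel of $\phi_0$ lies in $\pi_1F$ and contains $\gamma_3(\pi_1F)$. Since $H_1(F)$ injects into $B$, it lies in $(\pi_1F)'$. The group $(\pi_1F)'/\gamma_3(\pi_1F)$ is infinite cyclic and is generated by the longitude. So the hypotheses of Lemma \ref{L:base} hold, and $\rho(M_0,\phi_0)=0$.

The colour of the infection curve in a summand $\pm T_q$ is trivial if $q=p$, and it has order $p$ otherwise. Let $s_p$ be the average of the signatures of $T$ over the $p$th roots of unity. These signatures are non-positive, and they equal $-2$ at arguments strictly between $\pi/3$ and $5\pi/3$, so $s_p\neq0$. By \eqref{E:vanish}, Lemma \ref{L:sat}, (R4) and \eqref{E:sum},
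\[
0=\rho(M,\phi)=s_p\sum_{q\neq p}n_q=-s_pn_p.
\]
Thus $n_p=0$ for every prime $p$, which is a contradiction.
\end{proof}

\section{Applications}\label{S:appl}

\subsection{The Mazur pattern}

The Mazur pattern $P$ has winding number one, and $P(O)=O$. Together with the axis of its solid torus it forms the two-bridge link with fraction $14/3$, up to mirror image. With suitable orientations the Alexander polynomial of this link is
\[
\Delta(x,y)=x+x^{-1}+y+y^{-1}-xy-x^{-1}y^{-1}-1.
\]

\begin{cor}\label{C:mazur}
The Mazur pattern has $\rho(P)\neq0$. If $K$ is not algebraically slice, then no two of $K,P(K),P(P(K)),\ldots$ are topologically concordant.
\end{cor}

\begin{proof}
One crossing change turns $P$ into the core of the solid torus. So $Z_P$ is obtained from $\T\times[0,1]$ by surgery on a null-homotopic knot with framing $\epsilon=\pm1$. The polynomial $\lambda$ of this knot agrees with $\Delta$ up to a unit, and its symmetry and its value at $(1,1)$ give $\lambda=\epsilon\Delta$. Since $\Delta(-1,-1)=-7$, Lemma \ref{L:area} gives $\rho(P)\neq0$. The $m$th iterate of $P$ has invariant $m\rho(P)$, and Proposition \ref{P:free} applies.
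\end{proof}

\subsection{Satellite operators which are not homomorphisms}

Proposition \ref{P:survive} can be applied to several companions at once. This gives the following statement, which covers the Mazur pattern and the patterns $P_k$ with $k\geq1$.

\begin{cor}
Let $P$ be a pattern of winding number one such that $P(O)$ has Alexander polynomial one. If $\rho(P)\neq0$, then $P$ does not induce a homomorphism of the topological concordance group.
\end{cor}

\begin{proof}
If it did, then $P^m(T\#T)\#-P^m(T)\#-P^m(T)$ would be slice for every $m$. The $0$--surgery of this knot is obtained from a fixed manifold $M_0$ by inserting $Z_P^m$ along one torus and its mirror image along two others. These tori bound the exteriors of $T\#T$, $-T$ and $-T$, none of which is algebraically slice. For the Heisenberg colouring of the slice disc exterior, Proposition \ref{P:survive}, Lemma \ref{L:sat} and \eqref{E:vanish} give
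\[
0=\rho(M_0,\phi_0)+m\rho(P)-2m\rho(P).
\]
This contradicts (R3) when $m$ is large.
\end{proof}

\end{document}
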